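# A central limit theorem for the sphere problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error in counting integer points in a three-dimensional ball of random radius $R$, divided by $R\sqrt{\log R}$, is asymptotically Gaussian. The main new ingredient is a sharp bound for rational points near a curved analytic surface that is not a quadric. This bound also removes the $\varepsilon$ from the Robert–Sargos inequality.

## 1. Introduction

Write $e(t)=e^{2\pi it}$, let $r_3(n)$ count the representations of $n$ as a sum of three squares, and put

$$P(x)=\#\{v\in\mathbb Z^3:|v|^2\le x\}-\frac{4\pi}{3}x^{3/2},\qquad \sigma^2=\frac{8\pi^2}{21\zeta(3)}.$$

### Previous results

Heath-Brown [HB] proved that the normalised error in the circle problem has a non-Gaussian limiting density. Lamzouri [Lam] has given quantitative refinements. There are analogues for shifted circles [BCDL] and, by Gath [G], for norm balls in Heisenberg groups. In all these cases, boundedly many frequencies carry almost all of the variance.

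The sphere is different, because its normalised variance diverges. Jarník [J] proved

$$\int_0^XP(x)^2\,dx\sim\tfrac12\sigma^2X^2\log X.\tag{1}$$

Bleher and Dyson [BD] treated the corresponding average over the radius. Lau [Lau] improved the remainder in (1), and Hulse, Kuan, Lowry-Duda and Walker [HKLW] obtained a second main term with a power saving. They also state the value of the constant. For pointwise bounds, including $P(R^2)\ll R^{55/42+\varepsilon}$, see Bellotti and Kerr [BK]. To my knowledge, the existence of a nondegenerate limit law for $P$ has remained open.

### New results

**Theorem 1.** Let $t$ be a random variable with a density on $(0,\infty)$, and put $x=Xt$. As $X\to\infty$,

$$\frac{P(x)}{\sqrt{x\log X}}\longrightarrow N(0,\sigma^2)\quad\text{in distribution}.$$

In particular, if $R$ is uniform on $[0,T]$, then $P(R^2)/(R\sqrt{\log T})\to N(0,2\sigma^2)$.

It follows that $P(x)>0$ on a set of density $1/2$. By (1) and uniform integrability, the absolute moments of order less than $2$ over $[X,2X]$ converge to the Gaussian ones. The limit law also holds for a uniformly random integer $x\le X$, since $P(x)-P(\lfloor x\rfloor)\ll\sqrt x$.

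The proof rests on a counting theorem. A *quadric* means the zero set of a nonzero real polynomial of degree at most two.

**Theorem 2.** Let $f$ be real analytic on a connected open set $U\subset\mathbb R^2$. Suppose that $\det\nabla^2f$ never vanishes and that the graph of $f$ is not contained in a quadric. Fix a compact set $D\subset U$. For $Q\ge1$ and $\Delta\ge Q^{-2}$, let

$$Z=\{(q,a,b)\in\mathbb Z\times\mathbb Z^2\times\mathbb Z:\ Q\le q\le2Q,\ a/q\in D,\ |b/q-f(a/q)|\le\Delta\}.$$

**(a)** We have $|Z|\ll\Delta Q^4$.

**(b)** There is $c>0$ such that, if $\Delta\ll Q^{-2}$ and $0<r\le1$, then only $O(r^cQ^2)$ elements of $Z$ satisfy $0<|a_1-q|\le rQ$.

In the usual normalisation $q\le Q$, $|qf(a/q)-b|\le\delta$, part (a) gives $O(\delta Q^3+Q^2)$. The best previous bound I know is Huang's $O(\delta Q^3+Q^2e^{C\sqrt{\log Q}})$ [Hu], which holds for all sufficiently smooth surfaces of nonzero curvature. The hypothesis on quadrics cannot be dropped, since the graph of $x_1x_2$ contains $\gg Q^2\log Q$ such points.

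**Theorem 3.** Fix a real $\alpha\notin\{0,1,2\}$. For $N\ge1$ and $\Delta>0$, the number of integer solutions of

$$|n_1^\alpha-n_2^\alpha-n_3^\alpha+n_4^\alpha|\le\Delta N^\alpha,\qquad N\le n_1\le2N,\quad N/2\le n_2,n_3,n_4\le4N,$$

is $O_\alpha(N^2+\Delta N^4)$. If $\Delta=N^{-2}$ and $0<r\le1$, then only $O_\alpha(r^cN^2)$ solutions have $0<|n_1-n_2|\le rN$, where $c=c(\alpha)>0$.

Robert and Sargos [RS] proved the first bound with an extra factor $N^\varepsilon$. Huang [Hu] reduced the loss to a factor $e^{C\sqrt{\log N}}$ on the term $N^2$. Even a loss of $\log N$ would be too large for our proof of Theorem 1.

### Method and credits

We follow the strategy of Gath [G], which builds on [HB]. Gath approximates the error in mean square by an almost periodic series whose frequencies combine square roots with rationals from a singular series. He then groups the terms into asymptotically independent pieces and factors the characteristic function.

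For the sphere, the variance is spread evenly over about $\log X$ scales. We use square-root frequencies on one third of these scales and rational frequencies on the rest. We group the terms by scale, as in Bernstein's blocking method and the Salem–Zygmund theory of lacunary series. Theorem 3 supplies the fourth moments needed to factor the characteristic function.

Theorem 2 uses the lattice height functions of Eskin, Margulis and Mozes [EMM1]. Nearly isotropic rational planes are the main obstruction, as in [EMM2]. Lemma 3 controls them by an argument in the spirit of Dani–Margulis linearisation. For other uses of homogeneous dynamics in counting points near manifolds, see [BY].

Besides textbook facts, the proofs use only (1) and the inequalities (2) and (5) below.

## 2. Lattices attached to the surface

In Sections 2–4, implied constants may depend on $f$ and $D$. Put $H_x=\nabla^2f(x)$.

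Let $\mathcal V$ be the finite-dimensional space of functions that are polynomials of degree at most three in $x,f,\nabla f,\nabla^2f$. These functions are analytic. By Kleinbock and Margulis [KM, Proposition 3.4], every point of $U$ therefore has a neighbourhood in which, for some $\gamma\in(0,1]$,

$$|\{x\in S:\|\Psi(x)\|\le\eta\}|\ll\Big(\frac{\eta}{\sup_S\|\Psi\|}\Big)^\gamma|S|.\tag{2}$$

This is uniform over squares $S$, over $\eta>0$, and over nonzero vectors $\Psi$ with entries in $\mathcal V$, measured in the maximum norm. Their statement for discs gives the one for squares by circumscribing a disc.

By compactness, we may assume that $D$ is a half-open square of side $\rho_0\le1$ on which (2) holds, and that the closure of the concentric square $5D$ lies in $U$. *Dyadic squares* are the half-open squares obtained by repeatedly bisecting $D$. The letter $\rho$ always denotes one of their side lengths.

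Define linear maps of $\mathbb R\times\mathbb R^2\times\mathbb R$, of determinant one, by

$$g_\rho(x)(q,a,b)=\Big(\rho q,\ a-qx,\ \rho^{-1}\big[b-qf(x)-\nabla f(x)\cdot(a-qx)\big]\Big).$$

Put $\Lambda_\rho(x)=g_\rho(x)\mathbb Z^4$ and

$$F(y)=F_{x,\rho}(y)=\frac{f(x+\rho y)-f(x)-\rho\nabla f(x)\cdot y}{\rho^2}=\tfrac12y^TH_xy+O(\rho|y|^3).\tag{3}$$

Direct substitution gives

$$g_{\theta\rho}(x+\rho y)=a_\theta\,u_F(y)\,g_\rho(x),\tag{4}$$

where $a_\theta=\operatorname{diag}(\theta,1,1,\theta^{-1})$ and

$$u_F(y)(s,v,t)=\big(s,\ v-sy,\ t-sF(y)-\nabla F(y)\cdot(v-sy)\big).$$

Both $u_F(y)$ and its inverse have norm $O(1+|y|^2)$.

When $F(y)=\frac12y^THy$, we write $u_H$ for $u_F$. Thus

$$u_H(y)(s,v,t)=\big(s,\ v-sy,\ t-y^THv+\tfrac s2y^THy\big).$$

The maps $a_\theta$ and $u_H(y)$ preserve the quadratic form $\mathsf q_H(s,v,t)=v^THv-2st$.

**Lemma 1.** Let $p_1=p_3=5/4$ and $p_2=3/4$. For $i=1,2,3$,

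$$\int_{[-1/2,1/2]^2}\|a_\theta u_H(y)\omega\|^{-p_i}\,dy\longrightarrow0\qquad(\theta\to0),$$

uniformly for unit vectors $\omega\in\bigwedge^i\mathbb R^4$ and for $H$ in a compact set of invertible symmetric matrices.

*Proof.* The form $\mathsf q_H$ identifies $\bigwedge^3\mathbb R^4$ equivariantly with $\mathbb R^4$, with bounded distortion. So we may take $i\le2$. The map $a_\theta$ has eigenvalues $\theta,1,\theta^{-1}$. We call the corresponding components contracted, neutral and expanded.

For $\omega=(s,v,t)$, these components of $u_H(y)\omega$ are displayed above. The expanded component is a nonzero polynomial in $y$.

For $i=2$, use the standard basis $e_0,\dots,e_3$ and write

$$\omega=e_0\wedge\xi+\mu\,e_0\wedge e_3+\nu\,e_1\wedge e_2+\eta\wedge e_3,\qquad \xi,\eta\in\langle e_1,e_2\rangle.$$

The contracted component of $u_H(y)\omega$ is $e_0\wedge\xi$. One neutral coordinate is $\mu-y^TH\xi$. With $J$ denoting rotation by $\pi/2$, the expanded component is

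$$\Big[\eta-\mu y+\nu JHy+(y^TH\xi)y-\tfrac12(y^THy)\xi\Big]\wedge e_3.$$

Suppose this vanishes identically. The constant part gives $\eta=0$. The linear part gives $\mu=\nu=0$, since $JH$ is nonzero and has trace zero. The quadratic part gives $\xi=0$. So this polynomial is also nonzero.

The expanded components thus form a compact family of nonzero polynomials. Hence the integrand tends to zero in measure, uniformly.

It remains to prove uniform integrability. We have $\|u_H(y)\omega\|\asymp1$. If the contracted component is smaller than a suitable constant, then $\|a_\theta u_H(y)\omega\|\gg1$. Otherwise $|s|\gg1$ or $|\xi|\gg1$, and the integrand is at most $|v-sy|^{-5/4}$ or $|\mu-y^TH\xi|^{-3/4}$ respectively. Both functions are uniformly bounded in $L^{6/5}$. ∎

For a discrete subgroup $L\subset\mathbb R^4$, let $d(L)$ be its covolume in its span, with $d(0)=1$. For a unimodular lattice $\Lambda$, let $\alpha_i(\Lambda)$ be the maximum of $1/d(L)$ over subgroups of rank $i$. Primitive subgroups $L,L'$ of $\Lambda$ satisfy [EMM1, Lemma 5.6]

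$$d(L)\,d(L')\ge d(L\cap L')\,d\big(\Lambda\cap\operatorname{span}(L,L')\big).\tag{5}$$

Consequently, distinct primitive subgroups of rank $i$ satisfy

$$d(L)\,d(L')\ge\beta_i^{-2},\qquad \beta_1=\beta_3=\sqrt{\alpha_2},\quad\beta_2=\max(1,\sqrt{\alpha_1\alpha_3}).\tag{6}$$

Put $m_\rho(x)=1+\alpha_1(\Lambda_\rho(x))+\alpha_3(\Lambda_\rho(x))$. For a dyadic square $B$ of side $\rho$ and centre $x_B$, write $g_B=g_\rho(x_B)$ and $m_B=m_\rho(x_B)$. By (4), $m_\rho(x)\asymp m_B$ on $B$.

**Lemma 2.** We have $\int_Dm_\rho(x)^{5/4}dx\ll1$, uniformly in $\rho$. Hence any family $\mathcal F$ of dyadic squares of side $\rho$ and total area $A$ satisfies

$$\rho^2\sum_{B\in\mathcal F}m_B\ll A^{1/5}.\tag{7}$$

*Proof.* Put $h=\sum_{i=1}^3\alpha_i^{p_i}$, so that $\sum_i\beta_i^{p_i}\ll1+h^{5/6}$. Fix $B$ and let $\Lambda=\Lambda_\rho(x_B)$. Let $\omega_i$ be the exterior product of a basis of a subgroup attaining $\alpha_i(\Lambda)$.

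By (6), every other primitive subgroup of rank $i$ has covolume at least $1/\beta_i$. So (4) gives, for $x_B+\rho y\in B$,

$$\alpha_i(\Lambda_{\theta\rho}(x_B+\rho y))\le\max\big(\|a_\theta u_F(y)\omega_i\|^{-1},\ C_\theta\beta_i(\Lambda)\big).$$

Here $u_F(y)=u_H(y)+O(\rho)$ with $H=H_{x_B}$. If $\rho$ is small in terms of $\theta$, replacing $u_F$ by $u_H$ costs at most a factor $2$.

Given $\eta>0$, Lemma 1 therefore lets us fix a power $\theta$ of $1/2$ such that, for all small $\rho$,

$$\frac1{|B|}\int_Bh(\Lambda_{\theta\rho}(x))\,dx\le\frac\eta2h(\Lambda)+O_\theta\big(1+h(\Lambda)^{5/6}\big)\le\eta h(\Lambda)+O_\eta(1).$$

Also $h(\Lambda)\le Ch(\Lambda_\rho(x))$ on $B$, with $C$ independent of $\eta$. Choose $\eta=1/(2C)$ and sum over $B$. The integral $I(\rho)=\int_Dh(\Lambda_\rho(x))\,dx$ then satisfies $I(\theta\rho)\le\frac12I(\rho)+O(1)$ for small $\rho$, so it is bounded. Hölder's inequality gives (7). ∎

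## 3. Rational lines close to the surface

Call a dyadic square $B$ of side $\rho$ **$\delta$-ruled** if there are a rank-two subgroup $L\subset\mathbb Z^4$ with $d(g_BL)\le1$, a point $z\in B$, a unit vector $\xi\in\mathbb R^2$ and an affine function $l$ such that

$$(1,z+\tau\xi,l(\tau))\in\operatorname{span}L,\qquad|l(\tau)-f(z+\tau\xi)|\le\delta\rho^2\qquad(|\tau|\le\rho).$$

The next lemma is the only place where we use the hypothesis on quadrics.

**Lemma 3.** There is $c_1>0$ such that, for $\delta\ge\rho$, the $\delta$-ruled squares of side $\rho$ have total area $O(\delta^{c_1})$.

*Proof.* We may assume that $\delta$ is small. Let $M\asymp\delta^{-c_0}$ be a power of two, where $c_0>0$ is a small constant chosen at the end. All exponents written $O(1)$ are absolute.

By Lemma 2, the squares with $m_B>M$ have total area $O(1/M)$. Call the remaining $\delta$-ruled squares *marked*. Call a dyadic square of side $M\rho$ *rich* if it contains more than $C_1M$ marked squares, where $C_1$ is a large constant. The marked squares outside rich squares have total area $O(1/M)$. It remains to bound the area of the union $E$ of the rich squares.

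For a quadratic form $G$ on $\mathbb R^4$, put $G^x=G\circ g_\rho(x)^{-1}$. Let $\Psi_G(x)$ be the coefficient vector of $G^x-\mu\,\mathsf q_{H_x}$, where $\mu$ is chosen to cancel the coefficient of $st$. For fixed $G$ and $\rho$, the entries of $\Psi_G$ lie in $\mathcal V$. Its $s^2$ entry is

$$\rho^{-2}G(1,x,f(x)).\tag{8}$$

**Step 1.** *There is an absolute constant $C$ such that, for each $x\in E$, some nonzero integral form $G$ satisfies*

$$|\det G|\le M^C,\qquad\|\Psi_G(x)\|\le\delta M^C.\tag{9}$$

Let $x$ lie in the rich square $B_0$, and put $H=H_x$. For a marked square $B\subset B_0$ with data $L,z,\xi$, put $y_B=(z-x)/\rho$. By (3), the span of $g_\rho(x)L$ contains vectors

$$\big(1,\ y,\ \tfrac12y^THy+O(\delta M^3)\big),\qquad y=y_B+\tau\xi,\quad|\tau|\le1,\tag{10}$$

whose last coordinate is affine in $\tau$. Taking a second difference gives $\xi^TH\xi\ll\delta M^3$.

Thus $H$ is indefinite. Write $\frac12y^THy=\ell_1(y)\ell_2(y)$, where the linear map $(\ell_1,\ell_2)$ and its inverse are bounded. After relabelling, at least half the marked squares in $B_0$ have $\ell_1(\xi)\ll\delta M^3$.

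A strip of bounded width contains $y_B$ for only $O(M)$ squares $B\subset B_0$. If $C_1$ is large, we can therefore choose three of these squares, $B_1,B_2,B_3$, whose values $k_i=\ell_1(y_{B_i})$ differ pairwise by at least $1$. Let $L_1,L_2,L_3$ be their subgroups.

Nonzero vectors of $g_{B_i}\mathbb Z^4$ have length at least $1/M$, and $d(g_{B_i}L_i)\le1$. By Minkowski's second theorem and (4), the lattice $\Lambda_\rho(x)$ and its subgroups $g_\rho(x)L_i$ all have bases of norm $M^{O(1)}$. Since $\Lambda_\rho(x)$ is unimodular, the bases of the subgroups have integer coordinates of size $M^{O(1)}$ in the basis of $\Lambda_\rho(x)$.

Vanishing on three planes imposes nine linear conditions on the ten coefficients of a quadratic form. Cramer's rule therefore gives a nonzero integral form $G$ that vanishes on $L_1,L_2,L_3$ and has $\|G^x\|\le M^{O(1)}$. In particular, $|\det G|=|\det G^x|\le M^{O(1)}$.

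Consider the polynomial

$$p(y)=G^x(1,y,\ell_1(y)\ell_2(y)).$$

It has degree at most two in each of $\ell_1,\ell_2$. By (10), it is $O(\delta M^{O(1)})$ on a segment of each line $\ell_1=k_i$. These segments have length $\gg1$ and lie within $O(M)$ of the origin. Lagrange interpolation, first in $\ell_2$ and then in $\ell_1$, shows that all coefficients of $p$ are $O(\delta M^{O(1)})$.

Under the substitution $s=1$, $t=\ell_1\ell_2$, the ten quadratic monomials in $s,\ell_1,\ell_2,t$ remain distinct, except that $st$ and $\ell_1\ell_2$ coincide. Hence $G^x$ is within $O(\delta M^{O(1)})$ of a multiple of $\mathsf q_H=2(\ell_1\ell_2-st)$. This proves (9).

**Step 2.** *The set of $x$ for which (9) has a solution is small.*

The graph is not contained in a quadric, so by analyticity $G\mapsto\sup_D|G(1,x,f(x))|$ is a norm. By (8), every nonzero integral form therefore has $\sup_D\|\Psi_G\|\gg\rho^{-2}$. This supremum exceeds $1$, because $\rho\le\delta$ is small.

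For each nonzero integral $G$ with $|\det G|\le M^C$, let $\mathcal S_G$ be the family of maximal dyadic squares on which $\|\Psi_G\|\le1$. These squares are disjoint, and none equals $D$. Since $\delta M^C<1$, continuity shows that they cover the set where $\|\Psi_G\|\le\delta M^C$. Applying (2) to the parent of $S\in\mathcal S_G$ gives

$$|\{x\in S:\|\Psi_G(x)\|\le\delta M^C\}|\ll(\delta M^C)^\gamma|S|.\tag{11}$$

Let $\mathcal K=\{x\in D:m_\rho(x)\le M\}$, so that $|D\setminus\mathcal K|\ll1/M$. The union of all dyadic squares $S$ with $|S\cap\mathcal K|<|S|/2$ has area at most $2|D\setminus\mathcal K|$, as one sees by passing to maximal such squares. The remaining squares satisfy

$$\sum_G\ \sum_{\substack{S\in\mathcal S_G\\|S\cap\mathcal K|\ge|S|/2}}|S|\le2\int_{\mathcal K}\#\{G:|\det G|\le M^C,\ \|\Psi_G(x)\|\le1\}\,dx.$$

A form counted in the integrand has $G^x=\mu\,\mathsf q_{H_x}+O(1)$. Since $|\det\mathsf q_{H_x}|\gg1$, the determinant bound forces $\|G^x\|\le M^{O(1)}$. For $x\in\mathcal K$, the lattice $\Lambda_\rho(x)$ has a basis of norm $M^{O(1)}$, and $G^x$ has integer coefficients in that basis. So the integrand is at most $M^{O(1)}$.

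Together with Step 1 and (11), this gives

$$|E|\ll M^{-1}+\delta^\gamma M^{O(1)}.$$

Choosing $c_0$ small enough proves the lemma. ∎

## 4. Proofs of Theorems 2 and 3

We use Blichfeldt's elementary bound. If a finite subset $W$ of a lattice $\Lambda\subset\mathbb R^4$ spans a subspace $V$ of dimension $i\ge1$, then

$$|W|\ll\frac{\operatorname{vol}_i(\operatorname{conv}(W\cup\{0\}))}{d(\Lambda\cap V)}.\tag{12}$$

Indeed, a triangulation using all the points has $\gg|W|$ simplices, each of volume at least $d(\Lambda\cap V)/i!$.

### Proof of Theorem 2(a)

The bound is trivial if $\Delta>\rho_0^2$. Otherwise choose a dyadic side $\rho_*$ with $\sqrt\Delta\le\rho_*<2\sqrt\Delta$. Then $\rho_*Q\ge1$.

For a dyadic square $B$ of side $\rho\ge\rho_*$, put $\epsilon=\rho_*/\rho$ and $Z_B=\{(q,a,b)\in Z:a/q\in B\}$. Every $n=(q,a,b)\in Z_B$ satisfies

$$g_Bn=\rho q\,\big(1,\ y_n,\ F_{x_B,\rho}(y_n)+O(\epsilon^2)\big),\qquad y_n=\frac{a/q-x_B}{\rho}.\tag{13}$$

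Call a primitive rank-two subgroup $L\subset\mathbb Z^4$ *dominant in $B$* if $d(g_BL)<1/m_B$. By (6), each square has at most one dominant subgroup. Call a square $T$ of side $\rho_*$ *exceptional* if it has a dominant subgroup whose span equals the span of $Z_T$.

If $T$ is not exceptional, then (12) and (13) give

$$|Z_T|\ll(\rho_*Q)^4m_T,\tag{14}$$

whatever the dimension of the span of $Z_T$. By (7), these squares contribute $O(\rho_*^2Q^4)=O(\Delta Q^4)$.

Assign each exceptional $T$, with dominant subgroup $L$, to the largest dyadic square $B\supseteq T$ in which $L$ is dominant. Then

$$m_B^{-1}\ll d(g_BL)\le1.\tag{15}$$

The lower bound is clear if $B=D$. Otherwise $L$ is not dominant in the parent of $B$, and by (4) passing to the parent changes both $d(g_BL)$ and $m_B$ by bounded factors.

Let $Z_B^*$ be the union of the sets $Z_T$ over the squares $T$ assigned to $B$. It lies in the plane spanned by the dominant subgroup of $B$. We claim that, for any disc $\mathcal O$ of radius $\lambda$,

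$$\#\{n\in Z_B^*:y_n\in\mathcal O\}\ll(\lambda+\epsilon)\,m_B\rho^2Q^2.\tag{16}$$

If the set is nonempty, enlarge it by including every $Z_T$ that it meets. The enlarged set spans the plane. By (13), its points $g_Bn/(\rho q)$ lie on a segment of length $O(\lambda+\epsilon)$ at bounded distance from the origin. The convex hull of $0$ and the vectors $g_Bn$ therefore has area $O((\lambda+\epsilon)\rho^2Q^2)$. Now (12) and (15) give (16). In particular,

$$|Z_B^*|\ll m_B\rho^2Q^2.\tag{17}$$

Take $\lambda=(\epsilon+\rho)^{1/4}$. If two discs of radius $\lambda$ cover the points $y_n$ with $n\in Z_B^*$, then (16) gives $|Z_B^*|\ll\lambda m_B\rho^2Q^2$.

Otherwise three of these points are pairwise $\lambda$-separated. The corresponding vectors $g_Bn/(\rho q)$ lie on a line. Parametrise it as $(1,y_0+\tau\xi,\tilde l(\tau))$, where $y_0$ is one of the three points and $|\xi|=1$. By (3) and (13), the quadratic polynomial

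$$\tilde l(\tau)-\tfrac12(y_0+\tau\xi)^TH_{x_B}(y_0+\tau\xi)$$

is $O(\epsilon^2+\rho)=O(\lambda^4)$ at three $\lambda$-separated points of $[-2,2]$. By interpolation it is $O(\lambda^2)$ on $[-1,1]$. Hence $B$ is $O(\lambda^2)$-ruled.

By Lemma 3, the squares in this second case have total area $O(\lambda^{2c_1})$. We use (17) for them and apply (7) in both cases. For some $c_2>0$, this gives

$$\sum_{B\text{ of side }\rho}|Z_B^*|\ll(\rho+\rho_*/\rho)^{c_2}Q^2.\tag{18}$$

The sum of (18) over dyadic $\rho\in[\rho_*,\rho_0]$ is $O(Q^2)$. This proves (a). ∎

### Proof of Theorem 2(b)

We may assume that $r\ge1/Q$, since otherwise there are no points, and then that $Q$ is large. Thus $\rho_*\asymp1/Q$ and $\rho_*\ll r$. The points in question lie over the strip $|x_1-1|\le r$. The squares of side $\rho$ meeting this strip have total area $O(r+\rho)$.

By (7) and (14), the non-exceptional squares contribute $O(r^{1/5}Q^2)$.

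For each $\rho\le r^{1/4}$, the bounds (7), (17) and (18) show that the sets $Z_B^*$ contribute

$$\ll Q^2\min\big(r^{1/20},(\rho+\rho_*/\rho)^{c_2}\big)\le Q^2r^{1/40}(\rho+\rho_*/\rho)^{c_2/2}.$$

The sum over these $\rho$ is $O(r^{1/40}Q^2)$.

There are $O(r^{-1/2})$ dyadic squares of side greater than $r^{1/4}$. For each of them, $Z_B^*$ lies in a two-dimensional subspace. Each of the $O(rQ)$ allowed nonzero values of $a_1-q$ cuts out at most a line in that subspace, and a line contains $O(Q)$ points of $Z$. These squares therefore contribute $O(r^{1/2}Q^2)$. ∎

### Proof of Theorem 3

We may assume that $\Delta\ge N^{-2}$ and that $\Delta$ is small. Take

$$f(x)=(x_1^\alpha+x_2^\alpha-1)^{1/\alpha},\qquad U=\{x_1,x_2>0:\ x_1^\alpha+x_2^\alpha>1\}.$$

The set $U$ is connected. A solution gives $(q,a,b)=(n_1,(n_2,n_3),n_4)$, with $a/q$ in a fixed compact subset of $U$ and $b/q-f(a/q)\ll\Delta$. A computation gives

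$$\det\nabla^2f=-(\alpha-1)^2(x_1x_2)^{\alpha-2}f^{2-3\alpha}\ne0.$$

On the line $(x_1,x_2,x_3)=(3^{1/\alpha}(1+\tau),\,1+3\tau,\,3^{1/\alpha}(1+2\tau))$, we have

$$1-x_1^\alpha-x_2^\alpha+x_3^\alpha=-\alpha(\alpha-1)(\alpha-2)\tau^3+O(\tau^4).$$

So this line meets the graph with multiplicity exactly three. A quadric containing a surface of nonzero curvature is nonsingular, and a line meeting it with multiplicity at least three lies inside it. Hence the graph is not contained in a quadric, and Theorem 2 applies. ∎

## 5. An almost periodic approximation to $P$

Densities can be approximated in $L^1$. It therefore suffices to prove Theorem 1 when the density $w$ of $t$ lies in $C_c^\infty(0,\infty)$. Write $\mathbb E$ for expectation with $x=Xt$, and put

$$\mathcal E(x)=P(x)/\sqrt x,\qquad\mathcal L=\log X,\qquad K=\mathcal L^{1/10}.$$

By (1) and partial integration,

$$\mathbb E\,\mathcal E^2=(\sigma^2+o(1))\mathcal L.\tag{19}$$

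Let $J=\lfloor\mathcal L/(3K^2)\rfloor-1$, and define separated blocks of integers

$$I_j=\mathbb Z\cap\big(e^{jK^2},e^{(j+1)K^2-K}\big]\quad(1\le j\le J),\qquad\mathcal I=\bigcup_jI_j.$$

Every $n\in\mathcal I$ satisfies $n\le X^{1/3}e^{-K}$. Also $J(K^2-K)\sim\mathcal L/3$ and $J=o(\mathcal L)$.

For a reduced fraction $a/q$, put

$$\mathfrak g(a/q)=\Big(\frac1q\sum_{h\bmod q}e(ah^2/q)\Big)^3.$$

The evaluation of Gauss sums gives $|\mathfrak g(a/q)|^2=\kappa(q)q^{-3}$. Here $\kappa(q)$ equals $1$, $0$ or $8$ according as $q$ is odd, $q\equiv2\pmod4$, or $4\mid q$.

Fix an integer $A\ge1$. From now on, implied constants may depend on $A$ and $w$. The truncated singular series

$$\mathfrak S_A(n)=\sum_{q\le A}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\mathfrak g(a/q)e(-an/q)$$

is real and periodic. Define

$$b_n=-\frac{\mathfrak S_A(n)}{\sqrt n},\qquad\theta_n=\frac{A!}{n},\qquad c_n=\frac{\mathfrak g(-\theta_n)}{i\theta_n}.$$

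Both $b_n$ and $c_n$ are $O(n^{-1/2})$. Our approximation is

$$S(x)=2\operatorname{Re}\sum_{n\in\mathcal I}b_ne(\sqrt{nx})+2\operatorname{Re}\sum_{n\in\mathcal I}c_ne(\theta_nx).$$

Put $V=2\sum_{n\in\mathcal I}(b_n^2+|c_n|^2)$.

**Lemma 4.** There are constants $\sigma_A^2$, tending to $\sigma^2$ as $A\to\infty$, such that

$$V=(\sigma_A^2+o(1))\mathcal L,\qquad\mathbb E(\mathcal E-S)^2=(\sigma^2-\sigma_A^2+o(1))\mathcal L.$$

*Proof.* **The size of $V$.** We have $\sum_{a\ge1}\varphi(a)a^{-3}=\zeta(2)/\zeta(3)$, and the odd $a$ contribute $6/7$ of this sum. The mean value of $\mathfrak S_A^2$ is

$$s_A=\sum_{q\le A}\frac{\varphi(q)\kappa(q)}{q^3}\longrightarrow\frac67\Big(1+\frac13\Big)\frac{\zeta(2)}{\zeta(3)}=\frac{\sigma^2}2.$$

Hence $\sum_{\mathcal I}b_n^2\sim s_A\mathcal L/3$.

As $n$ ranges over the positive integers, $\theta_n$ ranges once over the positive reduced fractions $a/q$ with $a\mid A!$. We have $n=qA!/a$ and $|c_n|^2=\kappa(q)/(a^2q)$. The mean of $\kappa(q)1_{(a,q)=1}$ over $q$ is $\epsilon_a\varphi(a)/a$, where $\epsilon_a=5/2$ for odd $a$ and $\epsilon_a=1$ for even $a$. Hence $\sum_{\mathcal I}|c_n|^2\sim s_A'\mathcal L/3$, where

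$$s_A'=\sum_{a\mid A!}\frac{\epsilon_a\varphi(a)}{a^3}\longrightarrow\Big(\frac52\cdot\frac67+\frac17\Big)\frac{\zeta(2)}{\zeta(3)}=\sigma^2.$$

This proves the first assertion, with $\sigma_A^2=\frac23(s_A+s_A')\to\sigma^2$.

**The norm of $S$.** The difference of two distinct phases among $\pm\sqrt{nx}$ and $\pm\theta_nx$, $n\in\mathcal I$, has the form $\mu t+\nu\sqrt t$. One of the following holds:

- $\nu=0$ and $|\mu|\gg X^{1/3}$;
- $\mu=0$ and $|\nu|\gg X^{1/3}$;
- $|\mu|\ge e^KX^{2/3}$ and $|\nu|\le X^{2/3}$.

In each case, repeated integration by parts gives $\mathbb E\,e(\mu t+\nu\sqrt t)\ll X^{-10}$. Therefore $\mathbb ES^2=V+o(1)$.

**Correlation with the square-root frequencies.** Poisson summation gives the following identity of distributions in $R>0$:

$$\mathcal E(R^2)=-\sum_{k\ge1}\frac{r_3(k)}{\pi k}\cos(2\pi\sqrt kR)+\sum_{k\ge1}\frac{r_3(k)}{2\pi^2k^{3/2}R}\sin(2\pi\sqrt kR).$$

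Test it against $e(-\sqrt nR)$ times the smooth density of $R=\sqrt x$. For $n\in\mathcal I$ and $k\ne n$, we have $\sqrt X|\sqrt k-\sqrt n|\gg X^{1/3}$, and this quantity is $\gg\sqrt{Xk}$ when $k>2n$. Integration by parts shows that the oscillating terms have negligible sum. Thus

$$\mathbb E\big[\mathcal E(x)e(-\sqrt{nx})\big]=-\frac{r_3(n)}{2\pi n}+O(X^{-1/2}).\tag{20}$$

Counting lattice points in each residue class modulo a fixed $q$ gives

$$\sum_{n\le y}r_3(n)e(-an/q)=\frac{4\pi}3\,\overline{\mathfrak g(a/q)}\,y^{3/2}+O_q(y).$$

Hence $\sum_{n\le y}r_3(n)\mathfrak S_A(n)=\frac{4\pi}3s_Ay^{3/2}+O(y)$. Partial summation on each block yields

$$-\sum_{n\in\mathcal I}\frac{r_3(n)b_n}{2\pi n}=s_AJ(K^2-K)+O(J)=\sum_{n\in\mathcal I}b_n^2+o(\mathcal L).\tag{21}$$

**Correlation with the rational frequencies.** Let $\theta=\theta_n=a/q$ with $n\in\mathcal I$. Then $\theta X\ge X^{2/3}$ and $q\le X^{1/3}$. Put

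$$W(x)=\frac{w(x/X)}{X\sqrt x},\qquad W_\theta=\sum_{j=0}^{30}\frac{W^{(j)}}{(2\pi i\theta)^{j+1}}.$$

By telescoping,

$$-\big(W_\theta(x)e(-\theta x)\big)'=\big(W(x)-(2\pi i\theta)^{-31}W^{(31)}(x)\big)e(-\theta x).$$

Integrate this against $P$. The term with $W^{(31)}$ is negligible. So is the smooth part $-2\pi\sqrt x\,dx$ of $dP$, by repeated integration by parts. We obtain

$$\mathbb E\big[\mathcal E(x)e(-\theta x)\big]=\sum_{v\in\mathbb Z^3}W_\theta(|v|^2)\,e(-a|v|^2/q)+O(X^{-10}).$$

Apply Poisson summation in each residue class modulo $q$. The weight is smooth at scale $\sqrt X\ge qX^{1/6}$, so the nonzero frequencies are negligible. The zero frequency contributes

$$\mathfrak g(-\theta)\,2\pi\int_0^\infty W_\theta(x)\sqrt x\,dx=\frac{\mathfrak g(-\theta)}{i\theta}\Big(1+O\Big(\frac1{\theta X}\Big)\Big).$$

Therefore

$$\mathbb E\big[\mathcal E(x)e(-\theta_nx)\big]=c_n+O(X^{-1/2}).\tag{22}$$

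Since $\sum_{\mathcal I}(|b_n|+|c_n|)\ll X^{1/6}$, equations (20)–(22) give $\mathbb E[\mathcal ES]=V+o(\mathcal L)$. Expanding $\mathbb E(\mathcal E-S)^2$ and using (19) completes the proof. ∎

## 6. Proof of Theorem 1

**Lemma 5.** For fixed $A$ and fixed real $\tau$,

$$\mathbb E\exp(i\tau S/\sqrt{\mathcal L})\longrightarrow\exp(-\tau^2\sigma_A^2/2).$$

*Proof.* Write $S=Y_1+\dots+Y_{2J}$ as follows. First list the square-root terms in the blocks $I_1,\dots,I_J$. Then list the rational terms in the blocks $I_J,\dots,I_1$. Each summand has the form

$$Y=2\operatorname{Re}\sum_{n\in I}\gamma_ne(\Omega_nu),\qquad\gamma_n\ll n^{-1/2},$$

where $I$ is a block and

$$(u,\Omega_n)=(\sqrt t,\sqrt{Xn})\qquad\text{or}\qquad(u,\Omega_n)=(t,A!X/n).$$

The smallest frequency $\Omega_n$ of each summand is at least $e^{K/2}$ times every frequency of the earlier summands. In both cases $\Omega_n=Tn^\alpha$, with $\alpha\in\{1/2,-1\}$, and

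$$TN^\alpha\ge N^2\qquad(1\le N\le X^{1/3}).\tag{23}$$

Inequality (23) is the reason for using two kinds of frequency.

**Fourth moments.** For a finite family of real frequencies $\xi_\nu$ and a fixed bounded interval $\mathcal J$, the Fejér kernel gives the standard inequalities

$$\int_{\mathcal J}\Big|\sum_\nu z_\nu e(\xi_\nu u)\Big|^2du\ll\sum_{|\xi_\nu-\xi_\mu|\le1}|z_\nu z_\mu|\ll\int_{-1}^1\Big|\sum_\nu|z_\nu|e(\xi_\nu u)\Big|^2du.\tag{24}$$

Let $z_n\ll n^{-1/2}$ be arbitrary coefficients supported on $I$. Apply the first inequality to the square of $\sum_{N\le n<2N}z_ne(\Omega_nu)$. By (23) and Theorem 3, this sum has bounded $L^4$ norm. A block is covered by $O(K^2)$ such ranges, so

$$\Big\|\sum_{n\in I}z_ne(\Omega_nu)\Big\|_4\ll K^2\tag{25}$$

on every fixed bounded interval. Below, norms are taken over an interval containing the support of the density of $u$. On that support, passing between $t$ and $\sqrt t$ costs only constants.

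**Asymptotic independence.** Fix $l$ and write $Y=Y_l$. Let $\Omega$ be its smallest frequency, and put $v_l=2\sum_{n\in I}|\gamma_n|^2\ll K^2$. Let $\Gamma(u)$ be the density of $u$ multiplied by

$$\exp\big(i\tau(Y_1+\dots+Y_{l-1})/\sqrt{\mathcal L}\big).$$

This function is smooth, bounded and compactly supported. Apply (25) to the derivatives of the earlier summands. Since $\Omega\ge\sqrt X$, we get

$$\|\Gamma'\|_2\ll\mathcal Le^{-K/2}\Omega.\tag{26}$$

By (25), $Y$ has an antiderivative of $L^2$ norm $O(K^2/\Omega)$. Integration by parts gives

$$\int\Gamma Y\,du\ll\mathcal LK^2e^{-K/2}\ll\mathcal L^{-2}.\tag{27}$$

Next expand $Y^2-v_l$. Its frequencies are $\pm(\Omega_{n_1}+\Omega_{n_2})$, and $\Omega_{n_1}-\Omega_{n_2}$ with $n_1\ne n_2$. Put $r=e^{-K/4}$. Split the terms according to whether the absolute value of the frequency exceeds $r\Omega$.

By both inequalities in (24), followed by (25) with coefficients $|\gamma_n|$, the high-frequency part has an antiderivative of $L^2$ norm $O(K^4/(r\Omega))$. By (26), its integral against $\Gamma$ is $O(\mathcal LK^4e^{-K/4})$.

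The low-frequency part contains only differences, with $0<|n_1-n_2|\ll rn_1$. Restrict it to $N\le n_1<2N$. By (23), (24) and the second assertion of Theorem 3, the resulting sum has squared $L^2$ norm $O(r^c)$. Summing over the dyadic ranges, the whole low-frequency part has $L^2$ norm $O(K^2r^{c/2})$. Together these estimates give

$$\int\Gamma\,(Y^2-v_l)\,du\ll\mathcal L^{-2}.\tag{28}$$

**Factorisation.** Put $\phi_0=1$ and

$$\phi_l=\mathbb E\exp\big(i\tau(Y_1+\dots+Y_l)/\sqrt{\mathcal L}\big).$$

Use $e^{iz}=1+iz-z^2/2+O(|z|^3)$ with $z=\tau Y_l/\sqrt{\mathcal L}$. By (25), (27) and (28),

$$\phi_l=\phi_{l-1}\Big(1-\frac{\tau^2v_l}{2\mathcal L}\Big)+O(K^6\mathcal L^{-3/2}).$$

For large $X$, the factors in parentheses lie in $[0,1]$. The accumulated error after $2J$ steps is therefore $O(K^4\mathcal L^{-1/2})=O(\mathcal L^{-1/10})$. Since $\max_lv_l=o(\mathcal L)$ and $\sum_lv_l=V$, we conclude that

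$$\phi_{2J}=\exp\Big(-\frac{\tau^2V}{2\mathcal L}\Big)+o(1).$$

Lemma 4 completes the proof. ∎

By Lemmas 4 and 5 and the inequality $|e^{ia}-e^{ib}|\le|a-b|$,

$$\limsup_{X\to\infty}\Big|\mathbb E\exp\big(i\tau\mathcal E/\sqrt{\mathcal L}\big)-e^{-\tau^2\sigma_A^2/2}\Big|\le|\tau|\sqrt{\sigma^2-\sigma_A^2}.$$

Let $A\to\infty$. The characteristic function of $P(x)/\sqrt{x\log X}$ converges to $e^{-\tau^2\sigma^2/2}$ for every real $\tau$. Lévy's continuity theorem proves Theorem 1. ∎
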